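\documentclass[11pt]{article}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{A single exponential Erd\H os-Szekeres theorem\\ for two-dimensional arrays}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Fishburn and Graham extended the Erd\H os-Szekeres theorem from sequences to arrays: every large enough $N\times N$ array of distinct real numbers has a monotone, and even a lexicographically monotone, $n\times n$ subarray. The known bounds on $N$ were exponential in $n$ from below and doubly exponential from above, and Buci\'c, Sudakov, and Tran asked which is closer to the truth. We answer their question by showing that $N=2^{O(n^2\log^5 n)}$ suffices for both kinds of subarrays. The main step is a result on many sequences at once. Given $K$ sequences of length $2^{cK\log^5 n}$, there are $n$ indices on which a fraction $\Omega(1/n)$ of the sequences are monotone in the same direction, and this fraction is optimal. We also improve the upper bounds in every dimension $d\geq 3$, where the bound for lexicographic subarrays drops from triply to doubly exponential.
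\end{abstract}

\section{Introduction}\label{sec:intro}

By a 1935 theorem of Erd\H os and Szekeres \cite{ES}, among $(n-1)^2+1$ distinct real numbers written in a row, some $n$ appear in increasing or in decreasing order. There are several ways to carry this statement to higher dimensions. For versions concerning sequences of vectors, see \cite{Kr,BM,ST} and the recent paper \cite{Cao}. Here we study the version for arrays, introduced by Fishburn and Graham \cite{FG} in 1993.

A \emph{$d$-dimensional array of size $N$} is an injective function $f:[N]^d\to\mathbb{R}$, where $[N]=\{1,\dots,N\}$. A \emph{subarray of size $n$} is its restriction to a product $B_1\times\dots\times B_d$ of $n$-element sets. A subarray is \emph{monotone} if, for each $j\in[d]$, it increases along all of its lines in direction $j$ or decreases along all of them. It is \emph{lex-monotone} if there are signs $s_1,\dots,s_d\in\{1,-1\}$ and an ordering of the $d$ directions with the following property: for any two distinct points $x,y$, the difference $f(y)-f(x)$ has the sign of $s_j(y_j-x_j)$, where $j$ is the first direction in this ordering with $x_j\neq y_j$. Let $M_d(n)$ (resp.\ $L_d(n)$) be the least $N$ for which every $d$-dimensional array of size $N$ has a monotone (resp.\ lex-monotone) subarray of size $n$. Lex-monotone arrays are monotone, so $M_d(n)\leq L_d(n)$.

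Fishburn and Graham proved that these numbers are finite, with upper bounds of tower type for $d=2$ and of Ackermann type in general. From below, a random array gives $M_d(n)\geq 2^{\Omega(n^{d-1}\log n)}$. Buci\'c, Sudakov, and Tran \cite{BST} greatly reduced the upper bounds. In two dimensions they obtained
\[M_2(n)\leq 2^{2^{O(n)}}\qquad\text{and}\qquad L_2(n)\leq 2^{2^{O(n^2)}},\]
and they asked whether these two functions are closer to exponential or to doubly exponential. Our first result settles this question.

\begin{theorem}\label{plane}
We have $M_2(n)\leq L_2(n)\leq 2^{O(n^2\log^5 n)}$.
\end{theorem}

\noindent Thus $\log\log M_2(n)$ and $\log\log L_2(n)$ are both $\Theta(\log n)$. Equivalently to the upper bound, every $N\times N$ array has a lex-monotone subarray whose size is at least a fixed power of $\log N$, and the power can be taken to be $1/2-o(1)$. The earlier bounds gave size of order $\log\log N$ for monotone subarrays.

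For $d\geq 3$, the best bounds we are aware of come from \cite{BST} and from the work of Gir\~ao, Kronenberg, and Scott \cite{GKS}. They give $\log\log M_d(n)\leq n^{d-1+o(1)}$, and a triply exponential bound on $L_d(n)$. We improve both.

\begin{theorem}\label{higher}
For every fixed $d\geq 3$, we have $M_d(n)\leq L_d(n)\leq 2^{2^{O(n^{d-2}\log n)}}$.
\end{theorem}

Both theorems rest on the following result about sequences.

\medskip

\noindent\textbf{Many sequences at once.} Suppose we are given $K$ sequences and want $n$ indices on which all of them are monotone. Then the sequences must have length greater than $(n-1)^{2^K}$ in the worst case, and this length is enough \cite{Kr,BM}. Lichev \cite{Li} studied a variant in which about half of the sequences may be discarded. Applying the Erd\H os-Szekeres theorem to one row after another in this way is what produces the second exponential in the bound of \cite{BST}. We show that this exponential disappears if we keep only a fraction $\Omega(1/n)$ of the sequences.

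\begin{theorem}\label{many}
The following holds for some absolute constant $c$. Let $K\geq 1$, $n\geq 2$, and $N\geq 2^{cK\log^5 n}$ be integers, and let $f_1,\dots,f_K:[N]\to\mathbb{R}$ be injective. Then there is an $n$-element set $B\subset[N]$ such that at least $K/(16n)$ of the $f_i$ are increasing on $B$, or at least $K/(16n)$ of them are decreasing on $B$.
\end{theorem}

\noindent The fraction $1/(16n)$ is optimal up to a constant factor, see Remark~\ref{tight}.

\medskip

\noindent\textbf{Blocks and labels.} Our proof of Theorem~\ref{plane} uses the positive fraction Erd\H os-Szekeres theorem of Suk and Zeng \cite{SZ}, which we now recall.

\begin{theorem}[\cite{SZ}]\label{sz}
There is an absolute constant $0<c_0\leq 1$ with the following property. If $m>(k-1)^2$, then any sequence of $m$ distinct real numbers has $k$ disjoint subsequences (\emph{blocks}), each of length at least $c_0m/k^2$ and each ending before the next one starts, such that all choices of one entry per block are increasing or all are decreasing.
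\end{theorem}

\noindent Their proof works with large blocks in place of single entries. It labels every entry by the depth of the block structures that end there, and then finds two entries with equal labels that can be joined to give a deeper structure. We share this block viewpoint, and our use of labels resembles theirs, with two differences. First, we join two whole structures with equal labels, so that the length doubles at every step. A sequence then has to show the right sign only about $\log n$ times, rather than $n$ times. Second, each step may fail for a few of the sequences. The label records these failures, so they occur in the same sequences in both halves and do not multiply. Doubling by the pigeonhole principle is familiar from Hilbert's cube lemma and from Ramsey theory for trees \cite{PST}.

We prove Theorem~\ref{many} in Section~\ref{sec:many}, Theorem~\ref{plane} in Section~\ref{sec:plane}, and Theorem~\ref{higher} in Section~\ref{sec:higher}. Section~\ref{sec:remarks} describes what remains open. All logarithms are in base $2$. For nonempty sets $X,Y$ of real numbers, $X<Y$ means that $x<y$ for all $x\in X$ and $y\in Y$. We call $X$ and $Y$ \emph{separated} if $X<Y$ or $Y<X$.

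\section{A positive fraction of many sequences}\label{sec:many}

Throughout this section, fix injective functions $f_1,\dots,f_K:[N]\to\mathbb{R}$ and a number $0<\epsilon\leq 1$.

\begin{definition}\label{cube}
A \emph{cube of depth $j$} is a family of indices $x_u\in[N]$, one for each $u\in\{0,1\}^j$, together with a $K\times j$ matrix $\sigma$ with entries in $\{+,-,0\}$, called its \emph{label}, such that
\begin{enumerate}
\item every column of $\sigma$ has at most $\epsilon K$ zeros;
\item if $u$ and $v$ first differ in position $t$, with $u_t=0$ and $v_t=1$, then $x_u<x_v$, and for every $i\in[K]$,
\[f_i(x_u)<f_i(x_v)\ \text{ if }\sigma(i,t)=+,\qquad f_i(x_u)>f_i(x_v)\ \text{ if }\sigma(i,t)=-.\]
\end{enumerate}
\end{definition}

\noindent A zero entry imposes no condition, and a cube of depth $0$ is a single index. To build cubes, we need a partition in which two random blocks are almost always separated in almost every sequence. The partition we use is a $k$-d tree \cite{Be} with a large branching factor.

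\begin{lemma}\label{split}
Let $r\geq 2$ and $s\geq 1$ be integers. Every set $S\subset[N]$ of size $r^{2K}s$ can be partitioned into $r^{2K}$ blocks of size $s$ so that the following holds. If $X$ and $Y$ are independent uniformly random blocks, then with probability at least
\[1-r^{-K}-2^K(2/r)^{\epsilon K},\]
the sets $X$ and $Y$ are separated, and $f_i(X)$ and $f_i(Y)$ are separated for all but at most $\epsilon K$ values of $i$.
\end{lemma}

\begin{proof}
At stage $0$, cut $S$ into $r^K$ equal parts that are consecutive in the natural order. At stage $i$, for $i=1,\dots,K$, cut every current part into $r$ equal parts that are consecutive in the order given by $f_i$. The blocks are the parts after stage $K$. Let $X_i\supset X$ and $Y_i\supset Y$ be the parts after stage $i$. Given the earlier stages, $X_i$ and $Y_i$ are independent and uniform among the $r$ subparts of $X_{i-1}$ and of $Y_{i-1}$, respectively.

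We have $X_0=Y_0$ with probability $r^{-K}$, and otherwise $X$ and $Y$ are separated.

For $i\in[K]$, let $E_i$ be the event that $f_i(X_i)$ and $f_i(Y_i)$ are not separated. The values of $f_i$ on the subparts of $X_{i-1}$ span $r$ pairwise disjoint closed intervals, and the same is true for $Y_{i-1}$. At most $2r$ pairs of intervals, one from each family, intersect. Indeed, the nonempty intersections are pairwise disjoint, and each of them begins at the left endpoint of one of the $2r$ intervals. Hence $E_i$ has probability at most $2/r$, conditioned on any outcome of the earlier stages.

It follows that for each $J\subset[K]$, the events $E_i$ with $i\in J$ all occur with probability at most $(2/r)^{|J|}$. By the union bound, more than $\epsilon K$ of the events occur with probability at most $2^K(2/r)^{\epsilon K}$. Whenever $E_i$ does not occur, $f_i(X)$ and $f_i(Y)$ are separated.
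\end{proof}

\begin{lemma}\label{deep}
Let $H\geq 1$ and $r\geq 2^{1+(2H+2)/\epsilon}$ be integers. For $0\leq j\leq H$, every set of at least $r^{2Kj}$ indices contains a cube of depth $j$.
\end{lemma}

\begin{proof}
We use induction on $j$, the case $j=0$ being trivial. Suppose the statement holds for some $j<H$, and let $S$ be a set of exactly $r^{2K(j+1)}$ indices. Partition $S$ by Lemma~\ref{split} with $s=r^{2Kj}$, and fix a cube of depth $j$ in every block.

There are at most $3^{KH}$ possible labels. By the Cauchy-Schwarz inequality, the cubes in two independent random blocks have the same label with probability at least $3^{-KH}$. On the other hand, the conclusion of Lemma~\ref{split} fails with probability at most
\[r^{-K}+2^K(2/r)^{\epsilon K}\leq 2\cdot 2^{-(2H+1)K}\leq 4^{-KH}<3^{-KH}.\]
So there are blocks $X<Y$ whose cubes $(x_u)$ and $(y_u)$ have the same label $\sigma$, and for which $f_i(X)$ and $f_i(Y)$ are separated for all but at most $\epsilon K$ values of $i$.

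Set $z_{0u}=x_u$ and $z_{1u}=y_u$ for $u\in\{0,1\}^j$. Put a new column in front of $\sigma$, whose $i$-th entry is $+$ if $f_i(X)<f_i(Y)$, is $-$ if $f_i(Y)<f_i(X)$, and is $0$ otherwise. This column has at most $\epsilon K$ zeros, and it correctly describes the pairs of strings that differ in the first position. Every other pair lies within one of the two cubes and is described by $\sigma$. Thus we have a cube of depth $j+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{many}]
Set
\[h=\lceil\log n\rceil,\qquad H=8h^2,\qquad \epsilon=\frac{1}{8h},\qquad r=2^{1+8h(2H+2)}.\]
Then $\log r\leq 145h^3$, so $r^{2KH}\leq 2^{2320Kh^5}$. As $h\leq 2\log n$, this is at most $N$ when $c$ is large enough. By Lemma~\ref{deep}, there is a cube $(x_u)$ of depth $H$. Let $\sigma$ be its label.

The matrix $\sigma$ has at most $\epsilon KH$ zeros, so at least $K/2$ of its rows have at most $2\epsilon H$ zeros. In each such row, one of the two signs appears at least $(1/2-\epsilon)H$ times. Hence one sign does so in at least $K/4$ rows. We assume that it is $+$, as the other case is symmetric.

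Choose an $h$-element set $T\subset[H]$ uniformly at random. For each of these rows, the probability that all of its entries in the columns of $T$ equal $+$ is at least
\[\left(\frac12-\epsilon-\frac hH\right)^h=2^{-h}\left(1-\frac1{2h}\right)^h\geq 2^{-h-1}\geq\frac1{4n}.\]
So we can fix $T$ and a set $I$ of at least $K/(16n)$ rows with $\sigma(i,t)=+$ for all $i\in I$ and $t\in T$.

Consider the $2^h\geq n$ strings $u$ that vanish outside $T$. Any two of them first differ at a position in $T$. By Definition~\ref{cube}, the corresponding indices $x_u$ are distinct, and every $f_i$ with $i\in I$ is increasing on them. Any $n$ of these indices form the set $B$.
\end{proof}

\begin{remark}\label{tight}
The following construction shows that $K/(16n)$ cannot be replaced by $6K/n$. Let $K\geq n$, $h=\lceil\log n\rceil$, and $m=\lfloor 2^{K/(nh)}\rfloor$. Identify $[2^m]$ with $\{0,1\}^m$ in lexicographic order. Choose independent uniform signs $s_{i,t}\in\{1,-1\}$, and set $f_i(u)=\sum_{t=1}^m s_{i,t}u_t3^{-t}$. If $u<v$ first differ in position $t$, then $f_i(v)-f_i(u)$ has sign $s_{i,t}$.

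Among any $n$ strings, at least $h$ positions occur as the first difference of a pair. If $f_i$ is increasing (resp.\ decreasing) on these strings, then $s_{i,t}=1$ (resp.\ $s_{i,t}=-1$) at all such positions. For $h$ given positions and a given sign, the number of $i$ having that sign at all $h$ positions is binomial with mean at most $K/n$. By Chernoff's bound, it reaches $6K/n$ with probability at most $2^{-6K/n}$. Since $2m^h2^{-6K/n}<1$, for some choice of signs there is no $n$-element set on which $6K/n$ of the $f_i$ are monotone in the same direction. When $K\geq n^2$ and $n$ is large, the length $2^m$ far exceeds the bound in Theorem~\ref{many}.
\end{remark}

\section{Two-dimensional arrays}\label{sec:plane}

In this section we prove Theorem~\ref{plane}. We call $\{a\}\times[N]$ a \emph{row} and $[N]\times\{z\}$ a \emph{column}, and we write $f(a,\Omega)=\{f(a,z):z\in\Omega\}$. As in \cite{BST}, we look for a direction that dominates the comparisons. The next lemma finds one while keeping a positive fraction of the columns.

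\begin{lemma}\label{rows}
The following holds for some absolute constant $C$. Let $K\geq 2$, and let $f$ be a two-dimensional array of size $N\geq K^C$. Then, possibly after exchanging the two directions, there are rows $a_1<\dots<a_K$ and a set $\Omega$ of at least $N/K^{CK}$ columns such that
\[f(a_1,\Omega)<\dots<f(a_K,\Omega)\qquad\text{or}\qquad f(a_K,\Omega)<\dots<f(a_1,\Omega).\]
\end{lemma}

We first deduce the theorem from this lemma.

\begin{proof}[Proof of Theorem~\ref{plane}]
Let $n\geq 2$ and $K=16n^2$, and let $f$ be an array of size $N\geq K^{CK}2^{cK\log^5 n}$, where $c$ is the constant in Theorem~\ref{many}. Lemma~\ref{rows} gives rows $a_1,\dots,a_K$ and a set $\Omega$ of at least $2^{cK\log^5 n}$ columns. Apply Theorem~\ref{many} to the $K$ functions $f(a_i,\cdot)$ on the ordered set $\Omega$. We obtain $n$ columns in $\Omega$ and $K/(16n)=n$ of the rows $a_i$ that are monotone on these columns in the same direction.

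In the resulting subarray, two entries from different rows are compared according to the order of their rows, by Lemma~\ref{rows}. Two entries from the same row are compared according to the order of their columns. In each case the sign is the same for all pairs, so the subarray is lex-monotone. Finally, $\log\big(K^{CK}2^{cK\log^5 n}\big)=O(n^2\log^5 n)$.
\end{proof}

To prove Lemma~\ref{rows}, we color the entries according to their size. We set this up in any dimension $\ell\geq 2$, since it is needed again in Section~\ref{sec:higher}.

\begin{definition}\label{coloring}
Let $\Omega\subset[N]^\ell$, let $g:\Omega\to\mathbb{R}$ be injective, and let $q\leq N^\ell$ be a positive integer. List the points of $\Omega$ in increasing order of $g$, and cut the list into at most $q$ consecutive pieces of length at most $2N^\ell/q$. The \emph{$q$-coloring by $g$} gives each point the number of its piece. Given $0<\alpha\leq 1$, a point $x\in\Omega$ is \emph{$\alpha$-thin in direction $j$} if the line through $x$ in direction $j$ contains fewer than $\alpha N$ points with the color of $x$.
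\end{definition}

\noindent Note that a point with a larger color has a larger value of $g$.

\begin{lemma}\label{thin}
In the setting of Definition~\ref{coloring}, all but at most $4\alpha^{-2}q^{-1/(\ell-1)}N^\ell$ points of $\Omega$ are $\alpha$-thin in some direction.
\end{lemma}

\begin{proof}
We use the Loomis-Whitney inequality \cite{LW}: a finite set $Y\subset\mathbb{Z}^\ell$ satisfies $|Y|^{\ell-1}\leq\prod_{j=1}^\ell|Y_j|$, where $Y_j$ is the projection of $Y$ along direction $j$.

Let $X$ be a color class, and let $Y$ be the set of its points that are not $\alpha$-thin in any direction. Every axis-parallel line meeting $Y$ contains at least $\alpha N$ points of $X$. Hence $|Y_j|\leq|X|/(\alpha N)\leq 2N^{\ell-1}/(\alpha q)$ for each $j$, and
\[|Y|\leq\left(\frac{2}{\alpha q}\right)^{\ell/(\ell-1)}N^\ell\leq 4\alpha^{-2}q^{-1-1/(\ell-1)}N^\ell.\]
Summing over the at most $q$ color classes gives the bound.
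\end{proof}

\begin{proof}[Proof of Lemma~\ref{rows}]
Set $\alpha=c_0/(32K^2)$ and $q=\lceil 8/\alpha^2\rceil$, where $c_0$ is from Theorem~\ref{sz}. If $C$ is large, then $q\leq N^2$ and $N/8>(2K-1)^2$. Take the $q$-coloring of $[N]^2$ by $f$. By Lemma~\ref{thin}, at least $N^2/2$ points are $\alpha$-thin in some direction. After exchanging the directions if necessary, at least $N^2/4$ points are $\alpha$-thin in the direction of the columns, and we call these points \emph{thin}. Then at least $N/8$ columns contain at least $N/8$ thin points each.

Fix such a column $z$, and apply Theorem~\ref{sz} with $k=2K$ to the sequence of values at its thin points. We get sets of rows $A_1<\dots<A_{2K}$, each of size at least $c_0(N/8)/(2K)^2=\alpha N$, such that the values in column $z$ increase from block to block or decrease from block to block. Suppose that $(a,z)$ and $(a',z)$ have the same color, where $a\in A_{t-1}$ and $a'\in A_{t+1}$. The values on $A_t\times\{z\}$ lie between $f(a,z)$ and $f(a',z)$, so all of these points have that color as well. This is impossible, because $(a,z)$ is thin. Therefore, for every
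\[(a_1,\dots,a_K)\in A_1\times A_3\times\dots\times A_{2K-1},\]
we have $a_1<\dots<a_K$, and the colors of $(a_1,z),\dots,(a_K,z)$ are strictly monotone.

Altogether, we have found at least $(N/8)(\alpha N)^K$ pairs consisting of a column and such a $K$-tuple. There are at most $(Nq)^K$ ways to choose a $K$-tuple of rows and a sequence of $K$ colors. So one such choice is shared by a set $\Omega$ of at least $(N/8)(\alpha/q)^K$ columns. Since $q/\alpha=O(K^6)$, we have $|\Omega|\geq N/K^{CK}$ for large $C$. Each set $\{a_i\}\times\Omega$ has a single color, and these colors are strictly monotone in $i$. This gives the required order.
\end{proof}

\section{Higher dimensions}\label{sec:higher}

We turn to Theorem~\ref{higher}. The plan is to pick $d-1$ dominant directions one at a time, ignoring the order in which their slices appear. We then apply Theorem~\ref{many} in the last direction, and only afterwards make the other directions monotone. Fix a $d$-dimensional array $f$ of size $N$ and an integer $k\geq 2$.

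\begin{definition}\label{stack}
Let $0\leq i\leq d-1$, and let $A_1,\dots,A_i\subset[N]$ be sets of size $k$. Let $P\subset A_1\times\dots\times A_i$ and $\Omega\subset[N]^{d-i}$ be nonempty. For a tuple $p$, write $P_p$ for the set of members of $P$ that begin with $p$. The pair $(P,\Omega)$ is an \emph{$i$-stack} if the sets $f(P_p\times\Omega)$ and $f(P_{p'}\times\Omega)$ are separated whenever $p$ and $p'$ are distinct tuples of the same length with $P_p,P_{p'}\neq\emptyset$.
\end{definition}

\noindent The set consisting of the empty tuple, together with $\Omega=[N]^d$, is a $0$-stack. The first lemma below extends a stack by one direction. The second makes the directions of a stack monotone, and follows the density argument of Gir\~ao, Kronenberg, and Scott \cite{GKS}.

\begin{lemma}\label{extend}
There is a constant $D=D(d)$ with the following property. Let $0\leq i\leq d-2$ and $0<\delta\leq 1$, and suppose $N\geq(k/\delta)^D$. If $(P,\Omega)$ is an $i$-stack with $|\Omega|\geq\delta N^{d-i}$, then after permuting the last $d-i$ directions, there is an $(i+1)$-stack $(P',\Omega')$ with
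\[|P'|\geq\frac{k|P|}{8d}\qquad\text{and}\qquad|\Omega'|\geq(\delta/k)^{Dk^{d-1}}N^{d-i-1}.\]
\end{lemma}

\begin{lemma}\label{dense}
Let $\ell\geq 1$, $n\geq 2$, and $0<\gamma\leq 1$. Let $A_1,\dots,A_\ell$ be finite sets of integers, each of size at least $(n/\gamma)^{4(6n)^{\ell-1}}$, and let $Q\subset A_1\times\dots\times A_\ell$ have density at least $\gamma$. Suppose that for each $j\in[\ell]$ and each $p\in A_1\times\dots\times A_{j-1}$, we are given a linear order $\prec_p$ on $A_j$. Then there are $n$-element sets $B_j\subset A_j$ with $B_1\times\dots\times B_\ell\subset Q$ such that, for each $j$, the orders $\prec_p$ with $p\in B_1\times\dots\times B_{j-1}$ all agree with $<$ on $B_j$ or all agree with $>$ on $B_j$.
\end{lemma}

The theorem follows from these two lemmas and Theorem~\ref{many}, as we show first.

\begin{proof}[Proof of Theorem~\ref{higher}]
Let $n\geq 2$, and set
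\[\gamma=\frac{1}{16n(8d)^{d-1}},\qquad k=\left\lceil(n/\gamma)^{4(6n)^{d-2}}\right\rceil=2^{O(n^{d-2}\log n)}.\]
Define $\delta_0=1$ and $\delta_{i+1}=(\delta_i/k)^{Dk^{d-1}}$. Then $\log(k/\delta_i)\leq k^{O(1)}$ for $i\leq d-1$, where the implied constants depend only on $d$. Since $n\leq k$, we can choose $N=2^{k^{O(1)}}$ so that
\[N\geq(k/\delta_{d-1})^D\qquad\text{and}\qquad\delta_{d-1}N\geq 2^{ck^{d-1}\log^5 n}.\]
This $N$ is $2^{2^{O(n^{d-2}\log n)}}$. Let $f$ be an array of size $N$.

Start with the $0$-stack and apply Lemma~\ref{extend} $d-1$ times. After permuting the directions, we get a $(d-1)$-stack $(P,\Omega)$ with $P\subset A_1\times\dots\times A_{d-1}$, $|P|\geq(k/(8d))^{d-1}$, and $|\Omega|\geq\delta_{d-1}N$. As $|P|\leq k^{d-1}$, Theorem~\ref{many} applies to the functions $f(p,\cdot)$, $p\in P$, on $\Omega$. It gives an $n$-element set $B_d\subset\Omega$ and a set $Q\subset P$ of size at least $|P|/(16n)\geq\gamma k^{d-1}$, such that the functions $f(p,\cdot)$ with $p\in Q$ are monotone on $B_d$ in the same direction.

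Let $j\in[d-1]$ and $p\in A_1\times\dots\times A_{j-1}$. The nonempty sets $f(P_{(p,a)}\times\Omega)$, for $a\in A_j$, are pairwise separated, so they order the corresponding elements $a$. Extend this order arbitrarily to a linear order $\prec_p$ on $A_j$. Apply Lemma~\ref{dense} with $\ell=d-1$ to $Q$ and these orders, and let $B_1,\dots,B_{d-1}$ be the resulting sets.

Take distinct $x,y\in B_1\times\dots\times B_d$. Let $j$ be the first coordinate in which they differ, and let $p$ consist of their first $j-1$ coordinates. If $j<d$, then $f(x)<f(y)$ if and only if $x_j\prec_p y_j$. If $j=d$, then $p\in Q$, and the comparison is determined by the direction of $f(p,\cdot)$ on $B_d$. In both cases, $f(y)-f(x)$ has the sign of $s_j(y_j-x_j)$ for a sign $s_j$ that depends only on $j$. So this subarray is lex-monotone.
\end{proof}

It remains to prove Lemmas~\ref{extend} and~\ref{dense}.

\begin{proof}[Proof of Lemma~\ref{extend}]
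Let $\ell=d-i\geq 2$, and set
\[\beta=\frac{\delta}{16d},\qquad\alpha=\frac{\beta}{16dk},\qquad q=\left\lceil\frac{8}{\alpha^2\delta}\right\rceil^{\ell-1}.\]
Note that $q\leq(k/\delta)^{O(1)}$, so $k,q\leq N$ when $D$ is large. For $p\in P$, let $\chi_p$ be the $q$-coloring of $\Omega$ by $f(p,\cdot)$. By Lemma~\ref{thin}, all but at most $\delta N^\ell/2\leq|\Omega|/2$ points of $\Omega$ are $\alpha$-thin for $\chi_p$ in some direction. Hence there is one direction such that, for at least a fraction $1/(2d)$ of the pairs $(p,x)\in P\times\Omega$, the point $x$ is $\alpha$-thin for $\chi_p$ in that direction. We make it direction $i+1$. Write the points of $\Omega$ as $(a,z)$ with $a\in[N]$ and $z\in[N]^{\ell-1}$, and let $\Omega_z=\{a:(a,z)\in\Omega\}$. Call $z$ \emph{heavy} if $|\Omega_z|\geq\beta N$.

Choose $z$ at random with probability $|\Omega_z|/|\Omega|$, and then choose $a_1,\dots,a_k\in\Omega_z$ independently and uniformly. Each point $(a_t,z)$ is uniformly distributed on $\Omega$. Call a pair $(p,t)\in P\times[k]$ \emph{good} if $z$ is heavy and
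\[\chi_p(a_t,z)\neq\chi_p(a_{t'},z)\qquad\text{for all }t'\neq t.\]
The probability that $z$ is not heavy is at most $\beta N^\ell/|\Omega|\leq 1/(16d)$. Given that $z$ is heavy and $(a_t,z)$ is $\alpha$-thin for $\chi_p$ in direction $i+1$, the pair $(p,t)$ fails to be good with probability at most $k\alpha/\beta=1/(16d)$. So the expected fraction of good pairs is at least
\[\frac1{2d}-\frac1{16d}-\frac1{16d}=\frac3{8d}.\]
Consequently, with probability at least $1/(4d)$, there are at least $k|P|/(8d)$ good pairs. We call such an outcome $(z,a_1,\dots,a_k)$ \emph{successful}.

In a successful outcome $z$ is heavy, so the outcome has probability
\[|\Omega_z|^{1-k}/|\Omega|\leq(\beta N)^{1-k}/(\delta N^\ell).\]
Therefore there are at least $\delta\beta^{k-1}N^{\ell+k-1}/(4d)$ successful outcomes. Sort them according to the tuple $(a_1,\dots,a_k)$ and the table of colors $\big(\chi_p(a_t,z)\big)_{p\in P,\,t\in[k]}$. There are at most $N^kq^{k|P|}$ classes, and $k|P|\leq k^{d-1}$. Let $\Omega'$ be the set of values of $z$ in the largest class. For large $D$,
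\[|\Omega'|\geq\frac{\delta\beta^{k-1}}{4d\,q^{k|P|}}N^{\ell-1}\geq(\delta/k)^{Dk^{d-1}}N^{\ell-1}.\]

All outcomes in this class have the same good pairs. Let $A_{i+1}\subset[N]$ be a $k$-element set containing $a_1,\dots,a_k$, and let
\[P'=\{(p,a_t):(p,t)\text{ is good}\}.\]
Distinct good pairs give distinct members of $P'$, so $|P'|\geq k|P|/(8d)$.

We check that $(P',\Omega')$ is an $(i+1)$-stack. Since $P'\times\Omega'\subset P\times\Omega$, the condition of Definition~\ref{stack} is inherited for any two tuples that differ within their first $i$ coordinates. The remaining case is that of two members $(p,a_t)$ and $(p,a_{t'})$ of $P'$. Here $\chi_p$ is constant on each of $\{a_t\}\times\Omega'$ and $\{a_{t'}\}\times\Omega'$, and the two colors differ. So the corresponding sets of values are separated.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{dense}]
We use induction on $\ell$. If $\ell=1$, then $|Q|\geq\gamma(n/\gamma)^4\geq n^2$, and the Erd\H os-Szekeres theorem applies.

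Let $\ell\geq 2$, and put $m=\lceil 2n^2/\gamma\rceil\leq(n/\gamma)^4$ and $W=A_1\times\dots\times A_{\ell-1}$. By averaging, there is an $m$-element set $A\subset A_\ell$ such that $Q$ has density at least $\gamma$ in $W\times A$. Then at least a fraction $\gamma/2$ of the tuples $p\in W$ satisfy $(p,a)\in Q$ for at least $\gamma m/2\geq n^2$ elements $a\in A$. For each such $p$, the Erd\H os-Szekeres theorem gives $n$ of these elements on which $\prec_p$ agrees with $<$ or with $>$. There are at most $2m^n$ choices for this set and its direction. So one set $B_\ell$ and one direction work for all $p$ in some $Q'\subset W$ of density at least $\gamma'=\gamma/(4m^n)$. We have
\[n/\gamma'\leq(n/\gamma)^{4n+3}\leq(n/\gamma)^{6n}.\]
Hence the induction hypothesis applies to $Q'$ with $\gamma'$ in place of $\gamma$, and it gives $B_1,\dots,B_{\ell-1}$.
\end{proof}

\section{Final remarks}\label{sec:remarks}

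1. We now know that
\[2^{\Omega(n\log n)}\leq M_2(n)\leq L_2(n)\leq 2^{n^{2+o(1)}},\]
but we have not determined the correct power of $n$ in the exponent. Our proof first fixes $K$ rows, at a cost exponential in $K$, and then selects $n$ of them. Remark~\ref{tight} shows that the selection step needs $K=\Omega(n^2)$ in general. Is it true that $M_2(n)=2^{n^{1+o(1)}}$?

\medskip

\noindent 2. Theorem~\ref{many} is only needed for sequences of length exponential in $K$, up to logarithmic factors in the exponent. Does its conclusion still hold, for $K=16n^2$, when the sequences have length $2^{n^{1+o(1)}}$?

\medskip

\noindent 3. For $d\geq 3$, the gap between one and two exponentials remains. When $d=3$, Theorem~\ref{many} returns a subset of density $\Omega(1/n)$ of a $k\times k$ grid of lines. We need a full $n\times n$ grid inside it, and for an arbitrary subset of this density that requires $k$ to be exponential in $n$. Is $M_3(n)\leq 2^{n^{O(1)}}$?

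\end{document}
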